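\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Admissibility and minimaxity of generalized Bayes estimators
for general location families under general loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study generalized Bayes estimators of a $p$-dimensional location vector when
the error density has no symmetry and the loss need not be quadratic, convex or
differentiable. Under mild regularity conditions we prove the conjecture of
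Brown (1979) that priors of order $\|\theta\|^{2-p}$ give admissible estimators
whatever the density and the loss. Our condition on the prior is Brown's integral
test for the normal case. When a certain moment matrix is nonsingular, the test is
also necessary for smooth priors, light tails and monotone losses. Nonsingularity
also yields admissible minimax estimators for $p\ge3$ and proper Bayes minimax
estimators for $p\ge5$. It cannot be dispensed with. For losses arbitrarily close
to squared error and in every dimension, there is a smooth symmetric density under
which the best invariant estimator is admissible.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $X=\theta+Z$, where $\theta\in\R^p$ is unknown and $Z$ has a known density $f$.
An estimate $\delta$ incurs the loss $W(\delta-\theta)$. After a translation of $f$,
the best invariant estimator is $X$, which is minimax with constant risk.
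\citet{Stein1956} proved that $X$ is inadmissible for $p\ge3$ in the normal case,
and \citet{Brown1966} extended this to a wide class of pairs $(f,W)$. Two questions
follow. Which generalized Bayes estimators are admissible, and which of the
admissible ones dominate $X$?

For normal errors and quadratic loss both answers are known. \citet{Brown1971}
showed that the estimator $\delta_g$ based on a regular radial prior $g$ is
admissible if and only if
\begin{equation}\label{test}
 \int^\infty\frac{dr}{r^{p-1}\bar g(r)}=\infty ,
\end{equation}
where $\bar g(r)$ is the mean of $g$ on the sphere $\|\theta\|=r$.
\citet{Strawderman1971} found proper Bayes minimax estimators for $p\ge5$, and there
are none for $p\le4$ \citep{Brown1971}. Further admissible minimax estimators are in
\citet{Berger1976a} and \citet{FSW1998}.

Outside the normal case the theory is much less complete. By a heuristic argument,
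\citet{Brown1979} conjectured that $g(\theta)\sim\|\theta\|^\alpha$ with
$\alpha\le2-p$ gives an admissible estimator for general $f$ and $W$.
\citet{Berger1976b,Berger1976c} obtained rigorous results for convex losses, under a
special moment structure which arises in estimating one coordinate of $\theta$.
\citet{MT2008} established admissibility for such priors when $f$ is spherically
symmetric and $W$ is quadratic. In that setting, minimax generalized Bayes estimators
have been found for particular classes of $f$ by \citet{Maruyama2003},
\citet{MT2008}, \citet{FKS2008}, \citet{FS2008} and \citet{FMS2013}; see the review
by \citet{BS2012}. These arguments use the formula for the posterior mean and an
integration by parts that depends on spherical symmetry. We know of no construction
of admissible minimax estimators for general $(f,W)$. In this paper we answer both
questions without symmetry and without a quadratic loss.

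In Section 2 we estimate the posterior expected loss and the implicitly defined
estimator $\delta_g$. We require only that $W$ be a difference of convex functions
of polynomial growth, so absolute error, quantile losses and smooth bounded losses
are included.

In Section 3 we prove that \eqref{test} implies admissibility, which gives Brown's
conjecture for this class of problems. We also prove a converse. It involves the
matrix
\begin{equation}\label{A}
 A=E[\nabla W(Z)Z^\top],
\end{equation}
which must be nonsingular.

In Section 4 we show that, if $A$ is nonsingular and $L$ is large, the prior
\[
 (L^2+\theta^\top\Gamma^{-1}\theta)^{-\alpha/2},\qquad
 \Gamma=A^\top H^{-1}A,\quad H=\nabla_a^2E[W(Z+a)]\big|_{a=0},
\]
gives an admissible minimax estimator for $p\ge3$ and $\alpha=p-2$. For $p\ge5$ the
same holds for some $\alpha>p$, and then the prior is proper.

In Section 5 we show that Stein's phenomenon can disappear when $A$ is singular. For
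the loss $\|z\|^2+\epsilon\sum_j\log\cosh z_j$, with any $\epsilon>0$ and any $p$,
there is a smooth, even, compactly supported density for which $X$ is admissible.

Several of our ideas come from earlier work. The admissibility proof uses the method
of \citet{Blyth1951} with the radial cutoffs of \citet{Brown1971}, applied to the
prior as in \citet{BH1982} and \citet{MT2008}. The differential expressions in
Lemma \ref{lem:var} and Theorem \ref{thm:risk} are of the kind predicted by
\citet{Brown1979}, and are exact in the normal case in terms of the marginal density
\citep{Stein1981}. The role of moments such as \eqref{A}, and the device of making an
improvement flat by a large constant, are found in \citet{Brown1966} and
\citet{Berger1976b,Berger1976d}. The main obstacle in the converse is to turn an
improvement near infinity into an improvement everywhere; compare \citet{Brown1980}.
We do this by mixing two estimators, each of which gains where the other may lose.

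Finally we mention what is not covered. We do not treat discontinuous or
exponentially growing losses, or models with an ancillary statistic, and we do not
compute how large $L$ must be. Our tail condition is not optimized. For quadratic
loss it asks for one more moment than \citet{MT2008} need under spherical symmetry.

\section{Preliminaries}
\label{sec:prelim}

We write $\jb z=(1+\|z\|^2)^{1/2}$, and $B(x,r)$ for a closed ball. The letters $c$
and $C$ denote positive constants which may change from line to line. The risk is
$R(\theta,\delta)=E[W(\delta(\theta+Z)-\theta)]$, and admissibility refers to the
class of all estimators, randomized ones included.

\subsection{Tilted expected losses}

The following assumptions are in force throughout the paper.
\begin{description}
\item[W1] $W=V_1-V_2\ge0$, where $V_1,V_2$ are convex and $|V_j(z)|\le C\jb z^q$ for
 some $q\ge1$. Also $W(z)\to\sup W\le\infty$ as $\|z\|\to\infty$.
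\item[F1] $f(z)\le C\jb z^{-p-s}$ for some $s>q+2$.
\item[FW1] The function $\rho(a)=E[W(Z+a)]$ has its unique minimum at $0$ and is $C^2$
 near $0$, and $H=\nabla^2\rho(0)$ is positive definite.
\end{description}
The decomposition in {\bf W1} exists for every convex loss of polynomial growth. It
also exists for every $C^2$ loss with Hessian $O(\jb z^{q-2})$, $q\ge2$, as one sees by
adding a multiple of $\jb z^q$. After a translation of $f$, {\bf FW1} holds for
quadratic loss and any $f$. It also holds for any convex $W$ tending to infinity if $f$
is continuous and positive, because then $\nabla^2\rho(a)=\int f(u-a)\nabla^2W(du)$.

By {\bf W1}, $W$ has Lipschitz constant $O(\jb z^{q-1})$ on balls of fixed radius about
$z$, and it is differentiable almost everywhere. Let $\omega(z,\epsilon)$ be the sum over
$j=1,2$ of the diameter of the set of subgradients of $V_j$ on $B(z,\epsilon)$. If
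$V_1,V_2$ are differentiable at $z$, then
\begin{equation}\label{taylor}
 |W(u+h)-W(u)-h^\top\nabla W(z)|\le\|h\|\,\omega(z,\epsilon),
 \qquad u,\,u+h\in B(z,\epsilon).
\end{equation}
The next lemma takes the place of a bound on the second derivative of $W$.

\begin{lemma}\label{lem:osc}
Fix $M\ge1$ and $0\le i<s-q$. For $\|a\|\le M$ and $\eta>0$,
\[
 E\big[\jb Z^i\,\omega\big(Z+a,\min\{\eta\jb Z,M\}\big)\big]\le C\eta .
\]
\end{lemma}

\begin{proof}
Let $V$ be $V_1$ or $V_2$, let $0<\epsilon\le M$, and put $h=2\sqrt p\,\epsilon$. At a point
$z$ of differentiability, the function $u\mapsto V(z+u)-V(z)-u^\top\nabla V(z)$ is convex
and nonnegative. The ball $B(0,2\epsilon)$ lies in the convex hull of the points
$\pm he_j$, so on that ball the function is at most
\[
 S_h(z)=\sum_{j=1}^p\{V(z+he_j)+V(z-he_j)-2V(z)\}.
\]
Its subgradients on $B(0,\epsilon)$ therefore have norm at most $S_h(z)/\epsilon$.

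Integrate $S_h\ge0$ against a translate of a fixed nonnegative smooth bump which equals
one on $B(y,1)$. Replace $V$ by $V-V(y)$ and move the second differences onto the bump.
The result is at most $Ch^2\jb y^{q-1}$. Hence
\[
 \int_{B(y,1)}\omega(z,\epsilon)\,dz\le C\epsilon\jb y^{q-1}.
\]
Cover $\R^p$ by unit balls centered on a lattice and use {\bf F1}. The expectation in the
lemma is at most $C\eta\sum_y\jb y^{i+q-p-s}\le C\eta$.
\end{proof}

For a measurable function $v$ on $\R^p$ put
\[
 |v|_*=\sup_z|v(z)|/\jb z^2,\qquad \rho_v(a)=E[W(Z+a)v(Z)].
\]
We will use the following remark. Set $W(\infty)=\sup W$. By Fatou's lemma,
$a\mapsto\int W(z+a)\mu(dz)$ is lower semicontinuous on the compact space
$\R^p\cup\{\infty\}$. So if finite measures $\mu_n$ increase to $\mu$ and $F$ is a
nonempty closed set, then
\begin{equation}\label{dini}
 \inf_{a\in F}\int W(z+a)\mu_n(dz)\ \uparrow\ \inf_{a\in F}\int W(z+a)\mu(dz).
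\end{equation}

\begin{lemma}\label{lem:tilt}
\begin{enumerate}
\item If $|v|_*<\infty$, then $\nabla\rho_v(a)=E[\nabla W(Z+a)v(Z)]$. On $B(0,1)$ its norm
 and its Lipschitz constant are at most $C|v|_*$. In particular
 $E[\nabla W(Z+a)Z^\top]=A+O(\|a\|)$.
\item There are $\eta_0,c>0$ and $0<\epsilon_0<1$ with the following property. If $v\ge0$
 and $|v-1|_*\le\eta_0$, then
 \begin{align}
  \rho_v(a)&\ge\rho_v(0)+c &&\text{for }\|a\|\ge\epsilon_0,\label{gap}\\
  c\|\nabla\rho_v(a)\|^2\le\rho_v(a)-\min\rho_v&\le C\|\nabla\rho_v(a)\|^2
   &&\text{for }\|a\|\le\epsilon_0 ,\label{PL}
 \end{align}
 and $\rho_v$ is strongly convex on $B(0,\epsilon_0)$ with modulus $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from dominated convergence and Lemma \ref{lem:osc} with $i=2$.

Choose $\epsilon_0$ so that $\nabla^2\rho\ge H/2$ on $B(0,\epsilon_0)$. Part 1, applied to
$v-1$, gives the strong convexity for small $\eta_0$. By {\bf FW1} and lower
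semicontinuity, $\inf_{\|a\|\ge\epsilon_0}\rho(a)>\rho(0)$. By \eqref{dini} there is an $M$
such that the strict inequality persists when $\rho(a)$ on the left is replaced by
$E[W(Z+a);\|Z\|\le M]$. Now
\[
 \rho_v(a)\ge\{1-\eta_0(1+M^2)\}\,E[W(Z+a);\|Z\|\le M],\qquad
 \rho_v(0)\le\rho(0)+C\eta_0 .
\]
This gives \eqref{gap} for small $\eta_0$. The minimum of $\rho_v$ is then attained inside
$B(0,\epsilon_0)$, and \eqref{PL} follows from the strong convexity and the Lipschitz bound
on $\nabla\rho_v$.
\end{proof}

\subsection{Asymptotic behavior of generalized Bayes estimators}

A prior is a locally integrable function $g$ which is positive almost everywhere. A
generalized Bayes estimator is $\delta_g(x)=x+\gamma(x)$, where $\gamma(x)$ is any measurable
choice of a minimizer of
\[
 P_x(a)=\int W(z+a)f(z)g(x-z)\,dz .
\]
We use three conditions on $g$.
\begin{description}
\item[G1] There are $r_0\ge1$ and $0<b<s-q-2$ such that, whenever
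 $\|\eta\|\ge\|\theta\|\ge r_0$,
 \[
  c\,(\|\eta\|/\|\theta\|)^{-p-b}\le g(\eta)/g(\theta)\le C(\|\eta\|/\|\theta\|)^{2-p+b}.
 \]
\item[G2] $g(\theta+z)/g(\theta)\to1$ as $\|\theta\|\to\infty$, locally uniformly in $z$.
\item[G3] Outside some ball, $\ell=\log g$ is $C^2$ and
 $\|\nabla^j\ell(\theta)\|\le C\|\theta\|^{-j}$ for $j=1,2$.
\end{description}
Condition {\bf G1} allows every power from $\|\theta\|^{-p}$ to $\|\theta\|^{2-p}$, times
slowly varying factors. If {\bf F1} holds for all $s$, it allows every power. Note that
{\bf G3} implies {\bf G2}. Put
\[
 \tau(x)=\int_{\|z\|>\|x\|/5}\jb z^{q-p-s}g(x-z)\,dz .
\]

\begin{lemma}\label{lem:basic}
Assume {\bf G1} and {\bf G2}.
\begin{enumerate}
\item $\tau$ is integrable, and $\tau(x)\le C\|x\|^{-2}g(x)$ for $\|x\|\ge r_0$.
\item Let $v(z)=1\{\|z\|\le\|x\|/5\}\,g(x-z)/g(x)$. Then $|v-1|_*\to0$ as $\|x\|\to\infty$.
 For large $\|x\|$, every minimizer $\gamma(x)$ satisfies
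 \begin{equation}\label{nearmin}
  \|\gamma(x)\|<\epsilon_0,\qquad\|\nabla\rho_v(\gamma(x))\|^2\le C\tau(x)/g(x).
 \end{equation}
\item Minimizers of $P_x$ exist and are bounded uniformly in $x$. Every generalized Bayes
 estimator, randomized or not, has bounded continuous risk.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi(r)=\int_{B(0,r)}g$. By {\bf G1}, $\pi(r)\le C(1+r)^{2+b}$, and
$\pi(2\|x\|)\le C\|x\|^{p+b}g(x)$ for $\|x\|\ge r_0$. Fubini's theorem gives
\[
 \int\tau(x)\,dx\le\int\jb z^{q-p-s}\pi(6\|z\|)\,dz<\infty .
\]
The region $\|x-z\|\le2\|x\|$ contributes at most $C\|x\|^{q-s+b}g(x)$ to $\tau(x)$. In the
remaining region $\|z\|\ge\|x\|$ and $g(x-z)\le Cg(x)(\|z\|/\|x\|)^{2+b}$, so it contributes
at most $C\|x\|^{q-s}g(x)$. This proves part 1.

The weight $v$ is uniformly bounded by {\bf G1}, so $|v-1|_*\to0$ by {\bf G2}. The difference
$P_x(a)/g(x)-\rho_v(a)$ is nonnegative, and it is at most $C\tau(x)/g(x)$ for $\|a\|\le1$.
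Hence $\rho_v(\gamma(x))\le\min\rho_v+C\tau(x)/g(x)$, and \eqref{nearmin} follows from
\eqref{gap} and \eqref{PL}.

The function $P_x(a)$ is continuous in $a$, and also in $x$, because translation is
continuous in $L^1_{\rm loc}$ and {\bf G1} controls the tails. If $x_n\to x$ and
$\|a_n\|\to\infty$, then {\bf W1} gives
\[
 \liminf P_{x_n}(a_n)\ge\sup W\cdot\int f(z)g(x-z)\,dz>\inf_aP_x(a).
\]
The last inequality holds because $W$ is continuous and not constant. So minimizers exist and
are locally bounded, and by part 2 they are bounded. The loss of a generalized Bayes estimator
at $x$ is thus continuous in $\theta$ and at most $C\jb{x-\theta}^q$. The last claim follows from
{\bf F1} and the $L^1$ continuity of $\theta\mapsto f(\cdot-\theta)$.
\end{proof}

For smooth priors we need finer estimates. We say that $g$ is \emph{smooth at $\theta$ on the
scale $\lambda$}, with constant $K$, if
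\begin{equation}\label{scale}
\begin{gathered}
 \|\nabla^j\ell\|\le K\lambda^{-j}\quad\text{on }B(\theta,\lambda/2),\quad j=1,2,\\
 \int_{\|z\|>\lambda/4}\jb z^{q-p-s}g(x-z)\,dz\le K\lambda^{-2}g(x)
 \quad\text{for }x\in B(\theta,\lambda/4).
\end{gathered}
\end{equation}
Under {\bf G1} and {\bf G3} this holds with $\lambda=\|\theta\|$ for large $\|\theta\|$, by
Lemma \ref{lem:basic}. For $x\in B(\theta,\lambda/4)$ put
$v_x(z)=1\{\|z\|\le\lambda/4\}\,g(x-z)/g(x)$.

\begin{lemma}\label{lem:gamma}
Assume \eqref{scale} with $\lambda$ sufficiently large, and let $x=\theta+y$ with
$\|y\|\le\lambda/4$. Then
\begin{gather}
 \|\nabla\rho_{v_x}(\gamma(x))\|\le C\lambda^{-3},\qquad\|\gamma(x)\|\le C\lambda^{-1},\qquad
 \|\gamma(x)-\gamma(\theta)\|\le C\lambda^{-2}\jb y,\label{g1}\\
 \gamma(\theta)=H^{-1}A\nabla\ell(\theta)+o(\lambda^{-1}).\label{g2}
\end{gather}
If also $\|\nabla^3\ell\|\le K\lambda^{-3}$ on $B(\theta,\lambda/2)$, then
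\begin{equation}\label{g3}
 \gamma(x)-\gamma(\theta)=H^{-1}A\nabla^2\ell(\theta)\,y+o(\lambda^{-2})\jb y^2 .
\end{equation}
The constants and the $o$ terms, as $\lambda\to\infty$, depend only on $f$, $W$ and $K$.
\end{lemma}

\begin{proof}
For all $z$,
\begin{equation}\label{vexp}
 v_x(z)=1-z^\top\nabla\ell(x)+O(\lambda^{-2}\|z\|^2).
\end{equation}
This is Taylor's formula for $\|z\|\le\lambda/4$ and is trivial otherwise. In particular
$|v_x-1|_*\le C/\lambda$.

The difference $P_x/g(x)-\rho_{v_x}$ is nonnegative. On $B(0,1)$ it is $O(\lambda^{-2})$ and has
Lipschitz constant $O(\lambda^{-3})$, by \eqref{scale}. So $\|\gamma(x)\|<\epsilon_0$ by \eqref{gap},
and the minimality of $\gamma(x)$ gives the first bound in \eqref{g1}. By \eqref{vexp} and
Lemma \ref{lem:tilt},
\[
 \nabla\rho(\gamma(x))=\{A+O(\|\gamma(x)\|)\}\nabla\ell(x)+O(\lambda^{-2}).
\]
The strong convexity of $\rho$ now gives the second bound in \eqref{g1}. Since
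$\nabla\rho(a)=Ha+o(\|a\|)$, we also obtain \eqref{g2}.

Let $d=\gamma(x)-\gamma(\theta)$. The first bound in \eqref{g1}, used at $x$ and at $\theta$, gives
\[
 \nabla\rho_{v_\theta}(\gamma(x))-\nabla\rho_{v_\theta}(\gamma(\theta))
 =-\nabla\rho_{v_x-v_\theta}(\gamma(x))+O(\lambda^{-3}).
\]
The left side is $Hd+o(1)\|d\|$, because $\rho$ is $C^2$ near $0$ and $\nabla\rho_{v_\theta-1}$ has
Lipschitz constant $O(1/\lambda)$. For $\|z\|\le\lambda/4$,
\[
 \log v_x(z)-\log v_\theta(z)
 =-\int_0^1\!\!\int_0^1z^\top\nabla^2\ell(\theta+t_1y-t_2z)\,y\,dt_1\,dt_2 .
\]
Hence $|v_x-v_\theta|_*\le C\lambda^{-2}\|y\|$, which proves the third bound in \eqref{g1}. With the
bound on $\nabla^3\ell$, the same formula gives
\[
 \big|v_x-v_\theta+z^\top\nabla^2\ell(\theta)y\big|_*\le C\lambda^{-3}\jb y^2 .
\]
So $Hd+o(1)\|d\|=A\nabla^2\ell(\theta)y+O(\lambda^{-3}\jb y^2)$, and \eqref{g3} follows.
\end{proof}

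The last lemma gives the effect on the risk of a small change in $\delta_g$.

\begin{lemma}\label{lem:var}
Assume {\bf G1} and {\bf G3}, and let $r=\|\theta\|$ be large. Let $\psi:\R^p\to\R^p$ satisfy
$\|\psi\|\le1$. Suppose that $\|\nabla^j\psi\|\le Sr^{-j}$ on $B(\theta,r/4)$ for $j=0,1,2$, where
$S\le1$. Then
\begin{align*}
 R(\theta,\delta_g+\psi)-R(\theta,\delta_g)
 &=\frac{\dv(gA^\top\psi)(\theta)}{g(\theta)}+O(Sr^{-2}+S^2)\\
 &\quad+O\big(E[\jb Z^{q-1}\|\psi(\theta+Z)\|;\|Z\|>r/4]\big).
\end{align*}
\end{lemma}

\begin{proof}
Since $\gamma$ is bounded, the event $\|Z\|>r/4$ contributes the last term. On its complement apply
\eqref{taylor} with center $Z+\gamma(\theta)$ and $u=Z+\gamma(\theta+Z)$. By \eqref{g1} and
Lemma \ref{lem:osc}, the contribution is
\[
 E[\psi(\theta+Z)^\top\nabla W(Z+\gamma(\theta));\|Z\|\le r/4]+O(Sr^{-2}+S^2).
\]
Subtract $\psi(\theta)^\top\nabla\rho_{v_\theta}(\gamma(\theta))=O(Sr^{-3})$. By \eqref{vexp}, for all $z$,
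\[
 \psi(\theta+z)1\{\|z\|\le r/4\}-\psi(\theta)v_\theta(z)
 =\sum_jz_j(\partial_j\psi+\psi\,\partial_j\ell)(\theta)+O(Sr^{-2}\|z\|^2).
\]
Since $E[\nabla W(Z+\gamma(\theta))Z^\top]=A+O(1/r)$, we obtain
$\sum_{i,j}A_{ij}(\partial_j\psi_i+\psi_i\partial_j\ell)(\theta)+O(Sr^{-2})$. The sum equals
$\dv(gA^\top\psi)/g$.
\end{proof}

\section{Admissibility}
\label{sec:adm}

This section shows that the test \eqref{test}, which involves neither $f$ nor $W$, decides
admissibility. For the converse we need two more assumptions.
\begin{description}
\item[W2] In some linear coordinate system the following holds for each $i$. On every compact
 subset of $\{z:z_i\ne0\}$, the function $\sgn(z_i)\,\partial_iW(z)$ is almost everywhere bounded
 below by a positive constant.
\item[FW2] The matrix $A$ in \eqref{A} is nonsingular.
\end{description}
Assumption {\bf W2} says that a larger error in any one coordinate costs more. It is satisfied by
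the $\ell_k$ norms with $1\le k<\infty$ and by sums of Huber or quantile losses. It is also satisfied
by $w(\|z\|_Q)$, where $\|z\|_Q^2=z^\top Qz$ with $Q$ positive definite, if $w'$ is positive and
continuous on $(0,\infty)$. For this last loss {\bf FW2} holds for every $f$, since
\[
 A=Q\,E\big[w'(\|Z\|_Q)\|Z\|_Q^{-1}ZZ^\top\big].
\]
It also holds if the coordinates of $Z$ are independent and $W=\sum_iw_i(z_i)$ with $t\,w_i'(t)>0$
almost everywhere, since $A$ is then diagonal with positive entries.

Our main result on admissibility is the following.

\begin{thm}\label{thm:main}
Assume {\bf W1}, {\bf F1}, {\bf FW1} and {\bf G1}.
\begin{enumerate}
\item Assume {\bf G2}. If \eqref{test} holds, then $\delta_g$ is admissible.
\item Assume {\bf G3}, {\bf W2}, {\bf FW2}, and {\bf F1} for every $s$. Then $\delta_g$ is admissible
 if and only if \eqref{test} holds.
\end{enumerate}
\end{thm}

We record Brown's conjecture as a corollary before turning to the proof.

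\begin{corollary}\label{cor:brown}
Assume {\bf W1}, {\bf F1} and {\bf FW1}, and let $\|\cdot\|_\circ$ be any norm. If
$g(\theta)\sim\|\theta\|_\circ^\alpha$ as $\|\theta\|\to\infty$ with $-p\le\alpha\le2-p$, then $\delta_g$ is
admissible. The same is true if $g(\theta)\sim\|\theta\|_\circ^{2-p}\prod_{i=1}^n\log_i\|\theta\|_\circ$, where
$\log_i$ is the $i$-fold iterated logarithm.
\end{corollary}

These priors satisfy \eqref{test}, {\bf G2}, and {\bf G1} for every $b>0$. No smoothness of $g$ is
needed. For $\alpha<-p$ the prior is proper, so $\delta_g$ is admissible whenever it is unique, for
example if $W$ is strictly convex. Part 1 of the theorem covers this range without uniqueness if
$s>q+2-p-\alpha$.

Under the assumptions of part 2 the boundary is exact. The prior $\jb\theta^\alpha$ gives an admissible
estimator if and only if $\alpha\le2-p$, and $\|\theta\|^{2-p}\log^\beta(2+\|\theta\|)$ does so if and only
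if $\beta\le1$.

In both proofs we write $\kappa(r)=1/\{r^{p-1}\bar g(r)\}$. By {\bf G1}, $g(\theta)$ is comparable to
$\bar g(\|\theta\|)$ for $\|\theta\|\ge r_0$, and $\kappa$ varies by at most a fixed factor on each interval
$[r,2r]$ with $r\ge r_0$.

\begin{proof}[Proof of part 1 of Theorem \ref{thm:main}]
For large $n$ choose $N_n\ge2n$ with $T_n=\int_n^{N_n}\kappa\ge n$. Let $u_n(\theta)=1$ for $\|\theta\|\le n$,
let $u_n(\theta)=0$ for $\|\theta\|\ge N_n$, and let $u_n(\theta)=T_n^{-1}\int_{\|\theta\|}^{N_n}\kappa$ in between.
Let $S_n(x)$ be the Lipschitz constant of $u_n$ on $B(x,\|x\|/5)$. It vanishes unless
$n/2\le\|x\|\le2N_n$, and it is at most $C\kappa(\|x\|)/T_n$. Therefore
\begin{equation}\label{energy}
 \int gS_n^2\,dx\le CT_n^{-2}\int_{n/2}^{2N_n}\kappa(r)\,dr\le C/T_n\to0 .
\end{equation}
Let $P_{n,x}$ be $P_x$ with $g$ replaced by the finite prior $gu_n^2$, and put
\[
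 \Delta_n(x)=P_{n,x}(\gamma(x))-\inf_aP_{n,x}(a).
\]
We claim that, for all $x$ outside a fixed ball and all $n$,
\begin{equation}\label{regret}
 \Delta_n(x)\le C\{g(x)S_n(x)^2+\tau(x)\}.
\end{equation}
Write $u=u_n(x)$, $S=S_n(x)$ and $\gamma=\gamma(x)$, and let $v$ be as in Lemma \ref{lem:basic}. The region
$\|z\|>\|x\|/5$ contributes at most $C\tau(x)$ to $P_{n,x}(\gamma)$, and a nonnegative amount to every
$P_{n,x}(a)$. Fix a small $\eta>0$ and consider two cases.

If $S\ge\eta u$, then $u_n(x-z)\le CS\jb z$ for $\|z\|\le\|x\|/5$. Since $E\jb Z^{q+2}<\infty$,
\[
 \Delta_n(x)\le P_{n,x}(\gamma)\le Cg(x)S^2+C\tau(x).
\]
If $S<\eta u$, put $w(z)=v(z)u_n^2(x-z)/u^2$. Then $|w-v|_*\le CS/u\le C\eta$. So $|w-1|_*\le\eta_0$ when
$\eta$ is small and $\|x\|$ is large. By Lemma \ref{lem:tilt} and \eqref{nearmin},
\begin{align*}
 \Delta_n(x)&\le g(x)u^2\{\rho_w(\gamma)-\min\rho_w\}+C\tau(x)\\
 &\le Cg(x)u^2\{\|\nabla\rho_v(\gamma)\|^2+|w-v|_*^2\}+C\tau(x)\le C\{g(x)S^2+\tau(x)\}.
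\end{align*}
This proves \eqref{regret}.

For fixed $x$ we have $\Delta_n(x)\to0$ by \eqref{dini}. Also $\Delta_n(x)\le P_x(0)$, which is locally
bounded. So the integral of $\Delta_n$ over any ball tends to zero. Together with \eqref{energy},
\eqref{regret} and the integrability of $\tau$, this gives $\int\Delta_n\,dx\to0$.

Suppose that $R(\cdot,\delta)\le R(\cdot,\delta_g)$ for an estimator $\delta$. By Fubini's theorem,
\begin{align*}
 0&\le\int\{R(\theta,\delta_g)-R(\theta,\delta)\}\,gu_n^2\,d\theta\le\int\Delta_n\,dx,\\
 0&\le\int\{P_{n,x}(\delta(x)-x)-\inf_aP_{n,x}(a)\}\,dx\le\int\Delta_n\,dx ,
\end{align*}
where $P_{n,x}(\delta(x)-x)$ is averaged over any randomization. Let $n\to\infty$ and use Fatou's lemma.
The first line shows that the two risks agree almost everywhere. The second shows that
$P_x(\delta(x)-x)=\min P_x$ for almost every $x$, so that $\delta$ is also generalized Bayes. By
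Lemma \ref{lem:basic} both risks are continuous, and hence they agree everywhere.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:main}]
By part 1, it remains to prove inadmissibility when $\int^\infty\kappa<\infty$. In that case $r\kappa(r)$
is bounded. The assumptions and the convergence of this integral are unaffected by a linear change of
coordinates, so we use the coordinates of {\bf W2}.

We construct estimators $\delta_1$ and $\delta_2$ depending on a large radius $N$. Write
$D_j(\theta)=R(\theta,\delta_j)-R(\theta,\delta_g)$ and $r=\|\theta\|$. The parameters are chosen in the order
$k$, $J$, $J_1$, $m$, $\epsilon$, $r_1$, $N$. No constant depends on $N$.

\emph{An estimator which gains on bounded sets.}
For an integer $k\ge2$ and a large $J$ put
\[
 \phi(t)=\sgn(t)(|t|-J)_+^k,\qquad \Phi(a)=(\phi(a_1),\dots,\phi(a_p))^\top,\qquad
 \mathcal C=[-J,J]^p .
\]
With $\zeta=N^{-k-2}$ define
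\[
 \delta_2(x)=\delta_g(x)-\zeta\,1\{\|x\|\le2N\}\,\Phi(\delta_g(x)).
\]
For large $N$ the correction has norm at most $1/N$. It moves each coordinate toward $[-J,J]$ without
passing the nearer endpoint. So by {\bf W2},
\begin{equation}\label{d2a}
 D_2\le0\quad\text{on }\mathcal C .
\end{equation}
Suppose that $f$ has unbounded support. Since $\gamma$ is bounded, there are an index $i$ and a ball $B_0$
with $P(Z\in B_0)>0$ such that $|\delta_{g,i}(\theta+Z)|\ge J+2$ whenever $\theta\in\mathcal C$ and $Z\in B_0$.
On this event, for large $N$, the $i$th error is reduced by at least $\zeta$ and stays at least $1$ in
absolute value. By {\bf W2} the loss falls by at least $c\zeta$. Hence
\begin{equation}\label{d2b}
 D_2\le-c\zeta\quad\text{on }\mathcal C,\quad\text{if $f$ has unbounded support.}
\end{equation}

Next let $\theta\notin\mathcal C$ with $r\le N$, and put $t=\max_i|\theta_i|-J\in(0,r]$. In this paragraph
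$C_k$ may depend on $k$ but not on $J$, while $C_0$ and $c_0$ depend on neither. On the event
$\|Z\|\le r/4$ we have $\|X\|\le2N$ and, by \eqref{g1}, $\|\gamma(X)\|\le C_0/r$. There \eqref{taylor} bounds
the change in loss by
\[
 -\zeta\,\Phi(\delta_g(X))^\top\nabla W(Z)+\zeta\,\|\Phi(\delta_g(X))\|\,\omega(Z,C_0/r).
\]
On the same event,
\begin{align*}
 \|\Phi(\delta_g(X))\|&\le\sqrt p\,(t+\|Z\|+1)^k\le2\sqrt p\,t^k+C_k\jb Z^k,\\
 \|\Phi(\delta_g(X))-\Phi(X)\|&\le C_k(t^{k-1}+\jb Z^{k-1})/r .
\end{align*}
On the event $\|Z\|>r/4$, both $\|\Phi(\delta_g(X))\|$ and $\|\Phi(X)\|$ are at most $C_k\jb Z^k$. All moments
of $Z$ are finite, so Lemma \ref{lem:osc} gives
\begin{equation}\label{d2main}
 D_2(\theta)/\zeta\le-E[\Phi(\theta+Z)^\top\nabla W(Z)]+C_0t^k/r+C_k(1+t^{k-1})/r .
\end{equation}
Since $E[\nabla W(Z)]=\nabla\rho(0)=0$, the expectation in \eqref{d2main} equals
\[
 \sum_iE[\{\phi(\theta_i+Z_i)-\phi(\theta_i)\}\,\partial_iW(Z)].
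\]
Every integrand here is nonnegative by {\bf W2}. Each $Z_i$ takes both signs with positive probability,
because $\partial_iW(Z)$ has the sign of $Z_i$ and has mean zero. Keep only an index with $|\theta_i|=J+t$,
and only the event on which $Z_i$ has the sign of $\theta_i$. As $(t+y)^k-t^k\ge kt^{k-1}y+y^k$ for $y\ge0$,
the sum is at least $c_0kt^{k-1}+c_k$, where $c_k>0$ does not depend on $J$. Choose $k$ with
$c_0k\ge C_0+1$. Since $t\le r$ and $r>J$,
\[
 D_2(\theta)/\zeta\le-t^{k-1}-c_k+C_k(1+t^{k-1})/J .
\]
Fixing $J$ large enough, we obtain
\begin{equation}\label{d2c}
 D_2(\theta)\le-c\zeta\qquad\text{for }\theta\notin\mathcal C,\ r\le N .
\end{equation}
Finally, the correction has norm at most $C\zeta N^k$ and vanishes unless $\|Z\|\ge r-2N$. So
\begin{equation}\label{d2d}
 D_2(\theta)\le C\zeta N^k(N/r)^{3+b}\qquad\text{for }r\ge N .
\end{equation}

\emph{An estimator which gains outside a fixed ball.}
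Take $J_1\ge r_0$ so large that {\bf G3} applies for $\|x\|\ge J_1$. If $f$ has bounded support, require also
that $\mathcal C+\operatorname{supp}f\subset B(0,J_1)$. Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $0$
on $B(0,J_1)$ and to $1$ outside $B(0,2J_1)$. Fix $m>k+4+b$ and define
\[
 h(r)=\Big(\frac r{N+r}\Big)^m\exp\Big(-\int_r^\infty\kappa\Big),\qquad
 \psi(x)=-\epsilon\,\chi(x)\,\frac{h(\|x\|)}{\|x\|^p\,g(x)}\,(A^\top)^{-1}x ,
\]
and $\delta_1=\delta_g+\psi$. We have $h\le1$ and
\[
 \frac{h'(r)}{h(r)}=\frac{mN}{r(N+r)}+\kappa(r)\ge\frac{\min(r,N)}{2r^2}+\kappa(r).
\]
By {\bf G3}, $|\kappa'|\le C\kappa/r$, and so $|h^{(j)}|\le Ch/r^j$ for $j=1,2$. Hence, for small $\epsilon$ and
large $r$, Lemma \ref{lem:var} applies with $S=C\epsilon h(r)\kappa(r)$. The logarithmic derivative of $h\kappa$
is $O(1/r)$, so $\|\psi(\theta+z)\|\le CS\jb z^C$ for all $z$. The last remainder in that lemma is therefore
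$O(Sr^{-2})$. Moreover $\dv(gA^\top\psi)=-\epsilon r^{1-p}h'(r)$ for $r>2J_1$. Thus
\[
 D_1(\theta)\le\epsilon\,h(r)\kappa(r)\Big\{-c\,\frac{h'(r)}{h(r)}+Cr^{-2}+C\epsilon\kappa(r)\Big\}.
\]
Fix $\epsilon$ small, and then $r_1$ large. For $r\ge r_1$ and $N\ge r_1$ the expression in braces is at most
$-r^{-2}$. Also $h(r)\ge c$ for $r\ge N$, and $\kappa(r)\ge cr^{-1-b}$ by {\bf G1}. Hence
\begin{equation}\label{d1a}
 D_1(\theta)\le0\quad\text{for }r\ge r_1,\qquad
 D_1(\theta)\le-cr^{-3-b}\quad\text{for }r\ge N .
\end{equation}
Since $\|\psi(x)\|\le CN^{-m}\jb x^m$, we also have
\begin{equation}\label{d1b}
 D_1(\theta)\le CN^{-m}\quad\text{for }r\le r_1 .
\end{equation}
If $f$ has bounded support, then $D_1=0$ on $\mathcal C$ by the choice of $J_1$.

\emph{The mixture.}
Let $\mu=N^{1-m}/\zeta$. Consider the estimator which uses $\delta_1$ with probability $1/(1+\mu)$ and $\delta_2$
otherwise. Its risk exceeds that of $\delta_g$ by $(D_1+\mu D_2)/(1+\mu)$. Take $N$ large.

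If $f$ has bounded support and $\theta\in\mathcal C$, then $D_1+\mu D_2\le0$ by \eqref{d2a}. For every other
$\theta$ with $r\le N$, the bounds \eqref{d2b}, \eqref{d2c}, \eqref{d1a} and \eqref{d1b} give
\[
 D_1+\mu D_2\le CN^{-m}-cN^{1-m}<0 .
\]
For $r\ge N$, the bounds \eqref{d2d} and \eqref{d1a} give
\[
 D_1+\mu D_2\le(-c+CN^{k+4+b-m})\,r^{-3-b}<0 .
\]
So the mixture dominates $\delta_g$. If $W$ is convex, then by Jensen's inequality so does the nonrandomized
estimator $(\delta_1+\mu\delta_2)/(1+\mu)$.
\end{proof}

\section{Generalized Bayes estimators with respect to Student-type priors and their minimaxity}
\label{sec:minimax}

We now construct admissible estimators which dominate $X$. Assumption {\bf W2} is not needed, and {\bf F1} is
required only for one $s>q+2$. Under {\bf FW2} the matrix $\Gamma=A^\top H^{-1}A$ is positive definite. Put
\[
 \Lambda(\theta)=L^2+\theta^\top\Gamma^{-1}\theta,\qquad g_{\alpha,L}(\theta)=\Lambda(\theta)^{-\alpha/2},
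\]
and let $\delta_{\alpha,L}$ be the corresponding generalized Bayes estimator. The point of the next theorem is
that the error term is uniform over the whole parameter space.

\begin{thm}\label{thm:risk}
Assume {\bf W1}, {\bf F1}, {\bf FW1} and {\bf FW2}. Let $p\ge3$ and $p-2\le\alpha<p+s-q-2$. Then
$\delta_{\alpha,L}$ is admissible for every $L>0$. As $L\to\infty$, uniformly in $\theta\in\R^p$,
\begin{equation}\label{risk}
 R(\theta,\delta_{\alpha,L})=\rho(0)-\frac\alpha{\Lambda(\theta)}
 \Big\{p-\Big(\frac\alpha2+2\Big)\frac{\theta^\top\Gamma^{-1}\theta}{\Lambda(\theta)}+o(1)\Big\}.
\end{equation}
\end{thm}

\begin{corollary}\label{cor:minimax}
Assume {\bf W1}, {\bf F1}, {\bf FW1} and {\bf FW2}, and let $L$ be sufficiently large.
\begin{enumerate}
\item If $p\ge3$, then $\delta_{p-2,L}$ is admissible and minimax, and its risk is strictly smaller than that of
 $X$ at every $\theta$.
\item If $p\ge5$ and $p<\alpha<\min(2p-4,\,p+s-q-2)$, then $\delta_{\alpha,L}$ is a proper Bayes estimator with the
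 same properties.
\end{enumerate}
\end{corollary}

The dimensions $3$ and $5$ cannot be lowered in this generality, as the normal case shows. By \eqref{risk},
$\delta_{\alpha,L}$ is not minimax for large $L$ when $\alpha>2p-4$.

\begin{proof}[Proof of Theorem \ref{thm:risk} and Corollary \ref{cor:minimax}]
Write $g=g_{\alpha,L}$ and choose $b$ with $\max(0,\alpha-p)<b<s-q-2$. Then $g$ satisfies {\bf G1}, {\bf G2} and
\eqref{test}, so $\delta_{\alpha,L}$ is admissible by Theorem \ref{thm:main}.

Let $L\ge1$ and $\lambda=L+\|\theta\|$. We check \eqref{scale} with a constant independent of $L$ and $\theta$. The
bounds $\|\nabla^j\ell\|\le K\lambda^{-j}$ on $B(\theta,\lambda/2)$ are immediate for $j=1,2,3$. For
$x\in B(\theta,\lambda/4)$ the value $g(x)$ is comparable to $\lambda^{-\alpha}$. In the integral in \eqref{scale}, the
region $\|x-z\|>\lambda$ has $g(x-z)\le Cg(x)$ and contributes at most $C\lambda^{q-s}g(x)$. The remaining region
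contributes at most
\[
 C\lambda^{q-p-s}\int_{\|u\|\le\lambda}(L+\|u\|)^{-\alpha}du
 \le C\lambda^{q-s+b-\alpha}\int(1+\|u\|)^{-p-b}du\le C\lambda^{-2}g(x).
\]
So for large $L$, Lemma \ref{lem:gamma} applies at every $\theta$. In particular $\|\gamma\|\le C/L$ on $\R^p$.

Put $d(z)=\gamma(\theta+z)-\gamma(\theta)$. Then
\[
 R(\theta,\delta_{\alpha,L})=\rho(\gamma(\theta))+E[W(Z+\gamma(\theta)+d(Z))-W(Z+\gamma(\theta))].
\]
By \eqref{g2},
\[
 \rho(\gamma(\theta))=\rho(0)+\tfrac12\nabla\ell(\theta)^\top\Gamma\,\nabla\ell(\theta)+o(\lambda^{-2}).
\]
In the expectation, the event $\|Z\|>\lambda/4$ contributes $O(\lambda^{q-1-s})=O(\lambda^{-3})$. On its complement,
\eqref{taylor}, \eqref{g1} and Lemma \ref{lem:osc} allow us to replace the integrand by
$d(Z)^\top\nabla W(Z+\gamma(\theta))$ with a total error $O(\lambda^{-4})$. By \eqref{g3} and Lemma \ref{lem:tilt}, the
expectation is therefore $\tr\{A^\top H^{-1}A\nabla^2\ell(\theta)\}+o(\lambda^{-2})$. Hence
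\[
 R(\theta,\delta_{\alpha,L})-\rho(0)=\tfrac12\nabla\ell^\top\Gamma\,\nabla\ell+\tr(\Gamma\nabla^2\ell)+o(\lambda^{-2}).
\]
Now substitute
\[
 \nabla\ell=-\frac{\alpha\Gamma^{-1}\theta}{\Lambda},\qquad
 \nabla^2\ell=-\frac{\alpha\Gamma^{-1}}{\Lambda}+\frac{2\alpha\Gamma^{-1}\theta\theta^\top\Gamma^{-1}}{\Lambda^2}.
\]
Since $\Lambda$ is comparable to $\lambda^2$, this gives \eqref{risk}.

If $\alpha<2p-4$, the expression in braces in \eqref{risk} is at least $p-2-\alpha/2+o(1)$, which is positive for
large $L$. Then $\delta_{\alpha,L}$ has risk strictly below $\rho(0)$, the risk of $X$. It remains to check that
$\rho(0)$ is the minimax value. Take any $\alpha$ in $(p,\,p+s-q-2)$. The prior $g_{\alpha,L}$ is then proper, and by
\eqref{risk} the Bayes risk of its normalization tends to $\rho(0)$ as $L\to\infty$.
\end{proof}

\begin{example}
Let $W(z)=z^\top Qz$, and let $f$ be any density with mean zero, covariance matrix $\Sigma$ and
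$f(z)\le C\jb z^{-p-s}$ for some $s>4$. Then $H=2Q$ and $A=2Q\Sigma$. For $p\ge3$ and large $L$, the posterior mean
under the prior $(L^2+\theta^\top\Sigma^{-1}Q^{-1}\Sigma^{-1}\theta)^{1-p/2}$ is admissible and minimax. The density
may be skewed, multimodal or compactly supported.
\end{example}

\begin{example}
Let $W(z)=\sum_i|z_i|$. Suppose that the $Z_i$ are independent with median zero and continuous densities $f_i$, that
$f_i(0)>0$, and that {\bf F1} holds with $s>3$. Then $\Gamma$ is diagonal with entries $(E|Z_i|)^2/\{2f_i(0)\}$. For
$p\ge3$ and large $L$, the vector of posterior medians under $g_{p-2,L}$ is admissible and minimax.
\end{example}

\section{A singular problem without Stein's phenomenon}
\label{sec:singular}

One might expect that convexity of the loss makes {\bf FW2} unnecessary. This is false. Small rank of $A$ is familiar
when the loss ignores some coordinates \citep{Portnoy1975,Berger1976b,Berger1976c}. In the next theorem the loss is
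strongly convex and treats all coordinates alike.

\begin{thm}\label{thm:counter}
Let $p\ge1$, $\epsilon>0$ and
\[
 W(z)=\|z\|^2+\epsilon\sum_{j=1}^p\log\cosh z_j .
\]
There is an even $C^\infty$ density $f$ with compact support such that $X$ is the best invariant estimator and is
admissible.
\end{thm}

Here {\bf W1}, {\bf W2}, {\bf FW1}, and {\bf F1} for every $s$, all hold, and $X=\delta_g$ for $g\equiv1$. So for $p\ge3$,
neither part 2 of Theorem \ref{thm:main} nor Corollary \ref{cor:minimax} is true without {\bf FW2}.

\begin{proof}
Let $w(t)=t^2+\epsilon\log\cosh t$ and $d=(1,2,\dots,p)^\top$. We construct $Z=Td+Y$, with $T$ real and $Y_1=0$, so that
\begin{equation}\label{cond}
 E[\nabla W(Z)\mid Y]=0 .
\end{equation}
The odd functions $\varphi_j(t)=w'(jt)=2jt+\epsilon\tanh(jt)$, $1\le j\le p$, are linearly independent on every interval.
Indeed, $\varphi_j$ has a pole at $t=\sqrt{-1}\,\pi/(2j)$, where $\varphi_1,\dots,\varphi_{j-1}$ are analytic.

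Let $h$ be an even smooth density supported in $[-1,1]$. For $y\in\R^p$ consider the linear equations in
$\beta=(\beta_1,\dots,\beta_p)$,
\[
 \int w'(it+y_i)\Big\{1+\sum_j\beta_j\varphi_j(t)\Big\}h(t)\,dt=0,\qquad i=1,\dots,p .
\]
At $y=0$ the coefficient matrix is the nonsingular Gram matrix of the $\varphi_j$, and the solution is $\beta=0$. So for
small $y$ there is a unique solution $\beta(y)$, which is smooth and small. The substitution $t\mapsto-t$ shows that
$\beta(-y)=-\beta(y)$. For small $y$,
\[
 h_y(t)=\Big\{1+\sum_j\beta_j(y)\varphi_j(t)\Big\}h(t)
\]
is a probability density. Give $(Y_2,\dots,Y_p)$ an even smooth density supported in a sufficiently small ball, and let $T$
have the density $h_y$ given $Y=y$. Then $Z=Td+Y$ has an even smooth density with compact support, and \eqref{cond} holds.
In particular $\nabla\rho(0)=0$, so $X$ is the best invariant estimator. Note that $A=E[T\nabla W(Z)]\,d^\top$ has rank at
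most one.

By Jensen's inequality, it suffices to show that $\psi=0$ almost everywhere whenever $X+\psi(X)$ has risk at most $\rho(0)$.
We have $W(z+a)\ge W(z)+a^\top\nabla W(z)+\|a\|^2$, and $\nabla W(Z)$ is bounded. So for every $\theta$,
\begin{equation}\label{quad}
 E\|\psi(\theta+Z)\|^2\le-E[\psi(\theta+Z)^\top\nabla W(Z)],
\end{equation}
and the left side is bounded in $\theta$. Fix $\theta_0$, and put $\psi_\xi=\psi(\theta_0+\xi d+Z)$ and
$u(\xi)=(1-|\xi|/n)_+$. The integral
\[
 \int u^2(\xi+T)\,\psi_\xi\,d\xi=\int u^2(\xi)\,\psi(\theta_0+\xi d+Y)\,d\xi
\]
is a function of $Y$ alone. By \eqref{cond}, its inner product with $\nabla W(Z)$ has mean zero. Put
$I_n=\int u^2(\xi)E\|\psi_\xi\|^2d\xi$. Using \eqref{quad} and $|T|\le1$, we get
\begin{align*}
 I_n&\le\int E\big[\{u^2(\xi+T)-u^2(\xi)\}\,\psi_\xi^\top\nabla W(Z)\big]\,d\xi\\
 &\le C\int_{|\xi|\le n+1}\Big\{\frac{u(\xi)}n+\frac1{n^2}\Big\}E\|\psi_\xi\|\,d\xi
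 \le C(I_n/n)^{1/2}+C/n .
\end{align*}
Thus $I_n=O(1/n)$. Since $I_n$ is nondecreasing in $n$, it vanishes. So $E\|\psi(\theta+Z)\|^2=0$ at almost every point of
every line parallel to $d$. Integrating over $\theta\in\R^p$ gives $\int\|\psi(x)\|^2dx=0$.
\end{proof}

\end{document}
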